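# Counting arbitrary spanning subgraphs in dense graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\gamma>0$ be fixed and let $q\le(1-\gamma)/(\Delta+1)$. We prove that every $n$-vertex graph with minimum degree at least $(1-q)n$ contains at least
$$e^{-o(n)}\,n!\,\prod_{i=0}^{\Delta}(1-iq)^{n/(\Delta+1)}$$
labelled copies of every $n$-vertex graph with maximum degree $\Delta$, where $\Delta$ may grow with $n$. The degree condition is asymptotically that of the Bollobás–Eldridge–Catlin conjecture, and the count is attained by clique factors in Turán graphs. The case $\Delta=1$ is the bound of Cuckler and Kahn for perfect matchings. For each $c<1$, we also determine the exponential order of the least probability that a random bijection packs two $n$-vertex graphs with $(\Delta_1+1)(\Delta_2+1)\le cn$.

## 1 Introduction

A minimum degree condition which forces one copy of a spanning subgraph usually forces very many. By Dirac's theorem [9], an $n$-vertex graph with $n\ge3$ and minimum degree at least $n/2$ is Hamiltonian. Sárközy, Selkow and Szemerédi [26] showed that it has at least $c^nn!$ Hamilton cycles for some $c>0$. Cuckler and Kahn [8] then found the correct base of the exponential, both for Hamilton cycles and for perfect matchings. Bounds of the first kind are now known widely. For example, Montgomery and Pavez-Signé [21] obtained them for $\ell$-cycles, powers of tight cycles and factors in hypergraphs, by cutting the host at random into pieces of bounded size. The correct base is known in far fewer cases, and in each of them the subgraph has a very simple structure.

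In this paper we prove a bound of Cuckler–Kahn type which assumes nothing about the subgraph beyond its maximum degree (Theorems 1.1 to 1.3). To see what the bound should be, let $F$ be $\Delta$-regular and let $\delta(G)\ge(1-q)n$. Map the vertices of $F$ into $G$ in a random order, ignoring injectivity. A vertex with $i$ earlier neighbours has at least $(1-iq)n$ choices, and $i$ is uniform on $\{0,\dots,\Delta\}$. It follows that a proportion at least $\prod_{i\le \Delta}(1-iq)^{n/(\Delta+1)}$ of all maps are homomorphisms. We show that essentially the same proportion of all *bijections* are homomorphisms.

The difficulty is that the greedy process may neglect part of $G$. To correct this, give the vertices of $G$ weights and let the vertices of $F$ prefer heavy images. A vertex with $i$ earlier neighbours can always reach one of the $iqn+1$ heaviest vertices. So, when $q\le 1/(\Delta+1)$, the process can collect at least the average weight, whatever the weights are. Brouwer's fixed point theorem then gives weights under which $G$ is used almost evenly.

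Preferring heavy images costs entropy, and our main idea is a way to recover it. Each vertex chooses its image among those whose weight exceeds a personal threshold. We arrange that the thresholds determine the random order, and the Jacobian of this change of variables cancels the loss.

### 1.1 Dirac-type problems for general subgraphs

Two $n$-vertex graphs *pack* if one is a subgraph of the complement of the other. Bollobás and Eldridge [4] and Catlin [5] conjectured that graphs with maximum degrees $\Delta_1$ and $\Delta_2$ pack whenever
$$(\Delta_1+1)(\Delta_2+1)\le n+1.$$
In particular, minimum degree $(1-\frac1{\Delta+1})n$ should force every spanning subgraph with maximum degree $\Delta$. For clique factors this is the Hajnal–Szemerédi theorem [12]. A host with an independent set of more than $n/(\Delta+1)$ vertices shows that the degree cannot be lowered.

Sauer and Spencer [27] proved that $\Delta_1\Delta_2<n/2$ is sufficient. Kaul, Kostochka and Yu [16] showed that $(\Delta_1+1)(\Delta_2+1)\le 3n/5+1$ is sufficient when both degrees are at least $300$. The conjecture was proved for $\Delta_1=2$ in [1, 3] and, for large $n$, for $\Delta_1=3$ in [7] and for bipartite graphs of bounded degree in [6]. Very recently, Lin and Yang [19] proved it for every fixed $\Delta_1$ and all large $n$. According to [2], Kun announced a proof for large $n$ in 2009, but no manuscript has appeared. Our proofs use none of these results.

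### 1.2 Counting spanning subgraphs

The work of Cuckler and Kahn has been extended to trees by Joos and Schrodt [14], and to matchings and cycles in hypergraphs in [10, 11, 15, 18]. In these results the extremal host is random.

For clique factors under the Hajnal–Szemerédi condition, Pham, Sah, Sawhney and Simkin [22] found the count up to a factor $C^n$ and raised the problem of finding the optimal constant. For a general graph with fixed maximum degree $\Delta$, the spread measures of Allen, Böttcher, Kohayakawa and Neve [2] give $c^nn!$ labelled copies, for a small $c>0$, in hosts with minimum degree $(1-\frac1{2\Delta}+\gamma)n$.

Let $\operatorname{emb}(F,G)$ be the number of embeddings of $F$ into $G$, and set
$$\pi_d(q)=\prod_{i=0}^{d}(1-iq)^{1/(d+1)}.$$
Our main result is the following.

**Theorem 1.1.** *For each $\gamma>0$ there is $n_0$ such that the following holds for all $n\ge n_0$, $\Delta\ge1$ and $0<q\le(1-\gamma)/(\Delta+1)$. If $F$ and $G$ are $n$-vertex graphs with $\Delta(F)\le\Delta$ and $\delta(G)\ge(1-q)n$, then*
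$$\operatorname{emb}(F,G)\ge e^{-\gamma n}\,\pi_\Delta(q)^n\,n!.$$

Unless $\Delta$ is very large, each vertex can be charged according to its own degree.

**Theorem 1.2.** *In Theorem 1.1, if also $\Delta\le\sqrt n$, then*
$$\operatorname{emb}(F,G)\ge e^{-\gamma n}\,n!\prod_{v\in V(F)}\pi_{d_F(v)}(q).$$

Suppose $q=1/s$, where $s\mid n$ and $s=o(n)$, and let $G$ be the balanced complete $s$-partite graph. Then Theorem 1.2 is tight up to $e^{o(n)}$ for every disjoint union of cliques $F$, and Theorem 1.1 is tight for a $K_{\Delta+1}$-factor (see Proposition 2.7). Thus clique factors in Turán graphs asymptotically minimise the count over all pairs $(F,G)$. For $\Delta\ge2$ this minimum is exponentially smaller than the count in a random host, since $\pi_\Delta(q)<(1-q)^{\Delta/2}$.

Unlike [8, 19, 22], we need the slack $\gamma$ in the degree condition. Also, for fixed $\Delta\ge2$, we do not claim that $\pi_\Delta(q)$ is optimal when $1/q$ is not an integer. In the packing formulation, however, we obtain the optimal constant throughout the range. For $0<c<1$, let
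$$\kappa(c)=-\int_0^1\log(1-ct)\,dt=1+\frac{1-c}{c}\log(1-c).$$

**Theorem 1.3.** *Fix $0<c<1$. Over all pairs of $n$-vertex graphs whose maximum degrees satisfy $(\Delta_1+1)(\Delta_2+1)\le cn$, the least probability that a uniformly random bijection packs them is $\exp(-(\kappa(c)+o(1))n)$.*

As $\kappa(c)<1$, this probability exceeds $e^{-n}$ for large $n$. In particular, the constant $3/5$ in [16] can be replaced by any $c<1$ when $n$ is large.

Several ingredients of the proof are borrowed. Counting along a random order is Csikvári's argument that cliques minimise the number of proper colourings (see [28]). The form of Theorem 1.2 resembles the bound of Sah, Sawhney, Stoner and Zhao [25] for independent sets. Balancing a random assignment by a fixed point is familiar from economics [13], and our change of variables is modelled on Knothe's triangular map [17]. We also use Rödl's nibble [23], and we use the switchings of [27] as absorbers in the sense of Rödl, Ruciński and Szemerédi [24].

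## 2 Proofs

We prove Theorem 1.2 in Sections 2.1 to 2.4 and deduce the other results in Section 2.5. Logarithms are natural, and $t^+=\max\{t,0\}$. The notation $\alpha\ll\beta$ means that $\alpha$ is sufficiently small in terms of $\beta$.

Write $X=V(F)$ and $Y=V(G)$, and call the elements of $Y$ *locations*. The symbols $N(v)$, $N[v]$ and $d(v)$ refer to $F$. For $Z\subseteq Y$, let $\Gamma(Z)$ be the common neighbourhood of $Z$ in $G$, with $\Gamma(\emptyset)=Y$. Thus $|Y\setminus\Gamma(Z)|\le q|Z|n$. A *partial embedding* $\psi$ is an embedding of an induced subgraph of $F$ into $G$, and $\psi(A)$ denotes the image of the part of $A$ on which $\psi$ is defined.

Suppose that Theorem 1.2 fails for some $\gamma\in(0,1)$, and take a sequence of counterexamples with $n\to\infty$. By passing to a subsequence, we may assume that either $\Delta$ is constant (**Case A**) or $\Delta\to\infty$ (**Case B**). Choose constants
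$$1/K\ll 1/T,\,1/m\ll\eta\ll1/M\ll\alpha\ll\varepsilon\ll\gamma,$$
where $K,T,m$ are integers and, in Case A, also $\alpha\ll1/\Delta$. Set $b=1-\varepsilon$, so that $b-q\Delta\ge\gamma/2$.

### 2.1 Our main threshold lemma

Give each $v\in X$ a *reference set* $R(v)$. In Case A this is $N(v)$. In Case B it is a set of $m-1$ dummy points used only by $v$. Let $m_v=|R(v)|+1$.

Each vertex or dummy point $u$ receives an independent exponential *clock* $x_u$ with mean $1$. We ignore the null event that two clocks are equal. Independently, each vertex is declared *wild* with probability $\varepsilon$. Define
$$d^-(v)=|\{u\in N(v):x_u<x_v\}|,\qquad I_v=|\{u\in R(v):x_u<x_v\}|,\qquad \beta_v=bI_v/m_v.$$
Then $d^-(v)$ is uniform on $\{0,\dots,d(v)\}$ and $I_v$ is uniform on $\{0,\dots,m_v-1\}$.

Fix a *weighting* $w\in[0,M]^Y$, with mean $\bar w$. For $p\in(0,1]$, let $Q(p)$ be the $\lceil pn\rceil$th largest weight. For $y\in\mathbb R$, let $a(y)=|\{z:w(z)>y\}|/n$. Note that $Q(p)>y$ if and only if $p\le a(y)$.

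Fix $v\in X$. For $0\le i<m_v$, put $b_i=bi/m_v$ and
$$\Phi_i(y)=\frac1{b-b_i}\int_{b_i}^b\min\{Q(p),y\}\,dp.$$
This function is concave and piecewise linear, with right derivative
$$\frac{(\min\{a(y),b\}-b_i)^+}{b-b_i}.\tag{2.1}$$
It equals $y$ for $y\le0$, and it increases strictly until it reaches its maximum $\Phi_i(M)$. Hence any sequence $0=s_0<s_1<\dots<s_r$ with $r\le m_v$ determines unique numbers $M=\theta_0>\theta_1>\dots>\theta_r$ by
$$\Phi_i(\theta_{i+1})+s_{i+1}=\Phi_i(\theta_i)+s_i\qquad(0\le i<r).\tag{2.2}$$

**Definition 2.1.** The *threshold* $y_v$ of $v$ is defined as follows. If $v$ is wild, then $y_v=Q(b)-x_v$. Otherwise, let $s_1<\dots<s_{I_v}$ be the clocks in $R(v)$ which are strictly less than $x_v$, let $s_{I_v+1}=x_v$, and put $y_v=\theta_{I_v+1}$. In both cases set
$$\sigma_v=\frac{\min\{a(y_v),b\}-\beta_v}{b-\beta_v}.$$
We call $v$ *lucky* if $\sigma_v\ge\eta$ and $qd^-(v)\le\beta_v$.

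We always have $y_v\le M$ and $0<\sigma_v\le1$. If $v$ is wild, then $a(y_v)\ge b$ and $\sigma_v=1$.

The next lemma says that thresholds are high on average, and that they lose no information about the clocks.

**Lemma 2.2.** *The following hold for each $v\in X$ and $U\subseteq X$.*

*(i) $\mathbb E y_v\ge\bar w-1$.*

*(ii) Fix the set of wild vertices and all clocks outside $U$. The map $(x_u)_{u\in U}\mapsto(y_u)_{u\in U}$ is injective and piecewise affine. Its Jacobian determinant has absolute value $\prod_{u\in U}\sigma_u^{-1}$ almost everywhere.*

*(iii) For fixed clocks and wild vertices, $y_v$ is continuous in $w$. For fixed $w$, the distribution of $y_v$ has no atoms.*

*(iv) The vertex $v$ is unlucky with probability at most $2\eta M$. If $v$ is lucky, then*
$$a(y_v)-qd^-(v)\ge\sigma_v\,(b-qd^-(v))\ge\eta\gamma/2.$$

*Proof.* (i) Condition on $v$ not being wild and on the set $\{s_1<\dots<s_{m_v}\}$ of clock values in $R(v)\cup\{v\}$. Then $(x_v,y_v)$ is uniform among the pairs $(s_i,\theta_i)$ with $1\le i\le m_v$.

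Bounding the integrand by $y$ on the first interval of length $b/m_v$ gives
$$(m_v-i)\Phi_i(y)\le y+(m_v-i-1)\Phi_{i+1}(y),$$
where the last term is absent if $i=m_v-1$. Let $c_i$ be the common value of the two sides of (2.2). Taking $y=\theta_{i+1}$, we get
$$(m_v-i)c_i\le(\theta_{i+1}+s_{i+1})+(m_v-i-1)c_{i+1}.$$
Summing over $i$ shows that the average of $\theta_i+s_i$ over $1\le i\le m_v$ is at least $c_0=\frac1b\int_0^bQ$. Since $v$ is wild with probability $1-b$,
$$\mathbb E[x_v+y_v]\ge\int_0^bQ+(1-b)Q(b)\ge\int_0^1Q=\bar w.$$
As $\mathbb Ex_v=1$, this proves (i).

(ii) We use two properties. First, $y_u$ depends only on $x_u$ and the clocks strictly less than $x_u$. Second, when the other clocks are fixed, $y_u$ is strictly decreasing in $x_u$. The second property is clear if $u$ is wild. Otherwise, apply (2.2) to the clocks $s_1<s_2<\cdots$ in $R(u)$. As $x_u$ runs through $(s_i,s_{i+1}]$, the threshold decreases strictly, stays below $\theta_i$ and ends at $\theta_{i+1}$. Beyond the last clock $s_i$, it again decreases strictly and stays below $\theta_i$.

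Let $x\ne x'$ be clock vectors which agree outside $U$. Among the vertices $u$ with $x_u\neq x'_u$, choose one minimising $\min\{x_u,x'_u\}$, and suppose that $x_u<x'_u$. Any clock which is less than $x_u$ in either vector is the same in both. So, by the first property, lowering the $u$th coordinate of $x'$ to $x_u$ gives $u$ the threshold $y_u(x)$. By the second property, $y_u(x)>y_u(x')$. Hence the map is injective.

The map is piecewise affine by (2.2). When $U$ is ordered by its clocks, the Jacobian matrix is triangular, and by (2.1) its diagonal entries are $-1/\sigma_u$.

(iii) Both $Q(b)$ and $\Phi_i(y)$ are continuous in $(w,y)$. Each $\theta_{i+1}$ is the unique point at which the non-decreasing function $\Phi_i$ crosses a certain level, so it is continuous in $w$ by induction on $i$. There are no atoms because $y_v$ is strictly decreasing in $x_v$.

(iv) Fix everything except $x_v$. If $\sigma_v<\eta$, then $y_v\in[0,M]$ and $y_v$ is decreasing at rate greater than $1/\eta$. So these values of $x_v$ have Lebesgue measure at most $\eta M$, and $\mathbb P(\sigma_v<\eta)\le\eta M$.

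In Case A we always have $qd^-(v)=qI_v\le\beta_v$. In Case B, condition on $\tau=1-e^{-x_v}$, which is uniform on $[0,1]$. Then $I_v\sim\mathrm{Bin}(m-1,\tau)$ and $d^-(v)\sim\mathrm{Bin}(d(v),\tau)$. If $\tau\ge\eta/2$, Chebyshev's inequality shows that, with probability at least $1-\eta/2$, we have $I_v\ge(1-\varepsilon)\tau m$ and $d^-(v)\le(1+\varepsilon)\tau\Delta$. In this event,
$$qd^-(v)\le(1-\gamma)(1+\varepsilon)\tau\le(1-\varepsilon)^2\tau\le\beta_v.$$
So $v$ is unlucky with probability at most $\eta M+\eta\le 2\eta M$.

Finally, $(\min\{a(y_v),b\}-p)/(b-p)$ is non-increasing in $p<b$. Comparing $p=qd^-(v)$ with $p=\beta_v$ gives the last assertion. ∎

### 2.2 Finding a balanced partial embedding

Independently of everything else, give each $v\in X$ a sequence of $T$ independent *tickets*, each uniform on $Y\times[0,1]$, and a number $\xi_v$ uniform on $[2\eta,3\eta]$. The *round* of $v$ is $j(v)=\lceil K(1-e^{-x_v})\rceil$, which is uniform on $[K]$. For $u\ne v$, the placements $u\mapsto z$ and $v\mapsto z'$ *clash* if $z=z'$, or if $uv\in E(F)$ and $zz'\notin E(G)$.

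We build a partial embedding in rounds $j=1,\dots,K$. Let $f_j(z)$ be the unconditional probability that $z$ is unoccupied after the first $j-1$ rounds. These are deterministic numbers, defined recursively along with the process. In round $j$, the vertices $v$ with $j(v)=j$ act simultaneously as follows.

**A1** Let $Z$ be the set of images of the neighbours of $v$ placed in earlier rounds, and let $S_v=\{z\in\Gamma(Z):w(z)>y_v\}$. A ticket $(z,t)$ is *valid* if $z\in S_v$, $z$ is unoccupied and $tf_j(z)<\eta$. If $v$ has a valid ticket, it *bids* for the location $z_v$ on the first one.

**A2** If $f_j(z_v)>\xi_v$ and the bid clashes with no other bid of this round, then $v$ is placed at $z_v$.

After round $K$, remove all unlucky vertices. Let $\phi$ be the resulting partial embedding, let $U$ be its domain, and let $k=n-|U|$.

The expected number of tickets for $z$ in one round is $T/K$, so $f_{j+1}(z)\ge f_j(z)-T/K$. Also, $f_{j+1}(z)=f_j(z)$ if $f_j(z)\le2\eta$. Hence $f_j(z)\ge\eta$ for all $j$ and $z$.

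For $S\subseteq Y$, let $\mu_j(S)$ be the sum of $1/f_j(z)$ over the $z\in S$ which are unoccupied at the start of round $j$. Then $\mathbb E\mu_j(S)=|S|$. Call round $j$ *regular* if $|\mu_j(S)-|S||\le\eta^2n$ for every set of the form
$$S=\{z\in\Gamma(Z):w(z)>y\},\qquad |Z|\le2\Delta,\quad y\in\mathbb R.$$
The following concentration estimate is proved in the appendix.

**Lemma 2.3.** *With probability $1-o(1)$, uniformly in $w$, every round is regular.*

The *history* before round $j$ consists of all clocks, the set of wild vertices, and the tickets and numbers $\xi_u$ of the vertices in earlier rounds. It determines whether round $j$ is regular. Given the history, the bids in round $j$ are independent.

Suppose that round $j$ is regular and that $v$ is a lucky vertex in it. Since $|S_v|\ge(a(y_v)-qd^-(v))n$, Lemma 2.2(iv) gives
$$\mu_j(S_v)\ge(1-\varepsilon)\,\sigma_v\,(b-qd^-(v))\,n.\tag{2.3}$$
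Each ticket of $v$ is valid with probability $\eta\mu_j(S_v)/n\ge\eta^2\gamma/4$. Therefore, given the history, for every unoccupied $z\in S_v$ we have
$$\mathbb P(v\text{ bids})\ge1-\eta\qquad\text{and}\qquad\mathbb P(z_v=z\mid v\text{ bids})=\frac1{f_j(z)\,\mu_j(S_v)}.\tag{2.4}$$

We can now choose the weighting. Let $D=\sum_{v\text{ bids}}(w(z_v)-y_v)$, and note that every term of this sum is positive.

**Lemma 2.4.** *There is a weighting $w$ for which $\mathbb ED\le(1+\varepsilon)n$ and $\mathbb Ek\le3n/M$.*

*Proof.* Let $\ell(z)$ be the expected number of bids for $z$. We first check that $\ell$ is continuous in $w$. Use the same random data for all weightings. We claim that, for each $w$ and $j$, almost surely the bids and placements in the first $j$ rounds are constant on some neighbourhood of $w$.

If this holds for $j-1$, then $f_j$ is continuous in $w$ by dominated convergence. By Lemma 2.2(iii) the thresholds are continuous too. Moreover, almost surely none of the equalities $w(z)=y_v$, $tf_j(z)=\eta$ and $f_j(z)=\xi_v$ occurs in **A1** or **A2**. So the claim holds for $j$, and dominated convergence shows that $\ell$ is continuous.

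Apply Brouwer's theorem to the map on $[0,M]^Y$ which replaces each $w(z)$ by the point of $[0,M]$ nearest to $w(z)+1-\ell(z)$. At a fixed point, $\ell(z)<1$ implies $w(z)=M$, and $\ell(z)>1$ implies $w(z)=0$. Therefore
$$\sum_zw(z)\ell(z)=n\bar w-M\sum_z(1-\ell(z))^+.$$

By Lemma 2.2(iv), Lemma 2.3 and (2.4), each vertex fails to bid with probability at most $3\eta M$. Since $y_v\le M$, Lemma 2.2(i) gives
$$\mathbb E\sum_{v\text{ bids}}y_v\ge n(\bar w-1)-3\eta M^2n.$$
Subtracting this from the previous equation, we obtain
$$\mathbb ED+M\sum_z(1-\ell(z))^+\le(1+3\eta M^2)n\le(1+\varepsilon)n.\tag{2.5}$$
Both terms on the left are non-negative, so this proves the first bound.

Let $\rho(z)$ be the expected number of bids for $z$ which clash with another bid of the same round. A union bound over pairs of tickets gives
$$\sum_z\rho(z)\le n\cdot\frac{T^2}K(1+q\Delta)\le\eta n.$$
If $f_{K+1}(z)>3\eta$, then only a clash can cause a bid for $z$ to be rejected, so $1-f_{K+1}(z)=\ell(z)-\rho(z)$. Hence, for every $z$,
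$$f_{K+1}(z)\le3\eta+(1-\ell(z))^++\rho(z).$$
Summing over $z$, using (2.5) and allowing for the unlucky vertices, we get
$$\mathbb Ek\le4\eta n+(1+\varepsilon)n/M+2\eta Mn\le3n/M.\qquad∎$$

From now on, $w$ is the weighting given by Lemma 2.4.

### 2.3 Absorbing the remaining vertices

Let $\psi$ be a partial embedding, let $u$ be a vertex outside its domain, and let $h$ be a location outside its image. An embedded vertex $v$ is a *switch* for $(\psi,u,h)$ if
$$v\notin N(u),\qquad\psi(v)\in\Gamma(\psi(N(u)))\qquad\text{and}\qquad h\in\Gamma(\psi(N(v))).$$
In this case, moving $v$ to $h$ and placing $u$ at the old location of $v$ gives a larger partial embedding.

Call a partial embedding $\phi_0$, with domain $U_0$ of size $n-k_0$, *flexible* if the following holds. Whenever $\psi$ is defined on all of $U_0$ and differs from $\phi_0$ on at most $k_0$ vertices of $U_0$, each triple $(\psi,u,h)$ as above has at least $\alpha n$ switches $v\in U_0$ with $\psi(v)=\phi_0(v)$.

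**Lemma 2.5.** *With probability $1-o(1)$, either $k>n/\sqrt M$ or $\phi$ is flexible.*

*Proof.* Suppose that, once the clocks and wild vertices are revealed, we give some wild vertices $v$ a *target* $\Gamma(Z_v)$ with $|Z_v|\le\Delta$, in such a way that each lucky one satisfies
$$q(d^-(v)+|Z_v|)\le1-3\gamma/4.\tag{2.6}$$
Say that $v$ *succeeds* if it bids in its target, or is unlucky, or its round is not regular.

If $v$ is lucky, then $|S_v\cap\Gamma(Z_v)|\ge\gamma n/2$, because $a(y_v)\ge b$. So, by (2.4), given any history $v$ succeeds with probability at least $(1-\eta)(\gamma/2-\eta^2)/(1+\eta^2)\ge\gamma/3$. Thus, given the clocks and wild vertices, the successes stochastically dominate independent trials with probability $\gamma/3$. If every round is regular, then $\phi$ maps each successful vertex of $U$ into its target.

*Case A.* Greedily choose a set $X^*$ of at least $n/(\Delta+1)^2$ vertices with pairwise disjoint closed neighbourhoods. Call $v\in X^*$ a *candidate* if $d^-(v)=0$ and all of $N[v]$ is wild. These events are independent, and each has probability at least $\varepsilon^{\Delta+1}/(\Delta+1)$.

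Fix $h\in Y$ and $Z\subseteq Y$ with $|Z|\le\Delta$. Give each candidate the target $\Gamma(Z)$ and give its neighbours the target $\Gamma(\{h\})$. Then (2.6) holds. By Chernoff's bound, with probability $1-e^{-\Omega(n)}$ there are at least $2\alpha n$ candidates $v$ for which all of $N[v]$ succeeds. As there are $n^{O(1)}$ pairs $(h,Z)$, with probability $1-o(1)$ this holds for all of them and every round is regular.

Assume this, and that $k\le n/\sqrt M$. Given $(\psi,u,h)$, take $Z=\psi(N(u))$. From the $2\alpha n$ candidates, discard those whose closed neighbourhood contains a vertex outside $U$ or a vertex of $U$ on which $\psi\ne\phi$. At most $2k\le\alpha n$ are discarded, and the rest are switches.

*Case B.* Fix $W\subseteq X$ and $Z\subseteq Y$ with $|W|\le qn$ and $|Z|\le\Delta$. At least $\gamma n$ vertices have no neighbour in $W$. Call such a vertex $v$ a *candidate* if it is wild and $\beta_v\le\gamma/4$. These events are independent, and each has probability at least $\varepsilon\gamma/4$.

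Give each candidate the target $\Gamma(Z)$. Then (2.6) holds by the definition of lucky. With probability $1-e^{-\Omega(n)}$, at least $2\alpha n$ candidates succeed. Since $q\to0$ and $\Delta\le\sqrt n$, there are $e^{o(n)}$ pairs $(W,Z)$. So with probability $1-o(1)$ this holds for all of them and every round is regular.

Assume this, and that $k\le n/\sqrt M$. Given $(\psi,u,h)$, take $W=\psi^{-1}(Y\setminus\Gamma(\{h\}))$ and $Z=\psi(N(u))$. Discard the successful candidates which lie outside $U$, lie in $N(u)$, or have $\psi(v)\ne\phi(v)$. At most $2k+\Delta\le\alpha n$ are discarded, and the rest are switches. ∎

### 2.4 Counting embeddings

*Proof of Theorem 1.2.* Define $L$ by
$$Ln=-\sum_{v\in X}\mathbb E\log(b-qd^-(v)).$$
Then $0\le L\le\log(2/\gamma)$. Since $d^-(v)$ is uniform and $b-qi\ge(1-\varepsilon/\gamma)(1-qi)$ for $i\le\Delta$, we have
$$e^{-Ln}\ge(1-\varepsilon/\gamma)^n\prod_{v\in X}\pi_{d(v)}(q).\tag{2.7}$$
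Define the *score* of the process to be
$$\Xi=\sum_{v\in U}\Big(x_v+y_v-w(\phi(v))+\log f_{j(v)}(\phi(v))+\log(b-qd^-(v))\Big).$$

**Claim 2.6.** *For every partial embedding $\phi_0$ with domain $U_0$, and every $\lambda\in\mathbb R$,*
$$\mathbb P(\phi=\phi_0,\ \Xi\ge\lambda,\text{ and every round is regular})\le e^{-\lambda}\,((1-\varepsilon)n)^{-|U_0|}.$$

We first deduce the theorem from the claim. Let $\Theta=\sum_{v\in X}x_v-\Xi$. Then
$$\Theta=\sum_{v\notin U}x_v+\sum_{v\in U}(w(\phi(v))-y_v)+\sum_{v\in U}\log\frac1{f_{j(v)}(\phi(v))}+\sum_{v\in U}\log\frac1{b-qd^-(v)},$$
and every term here is non-negative. By the Cauchy–Schwarz inequality, the first sum has expectation at most $\sqrt{2n\,\mathbb Ek}\le\varepsilon n$. The second sum is at most $D$, and the fourth has expectation at most $Ln$. A location $z$ is filled in round $j$ with probability $f_j(z)-f_{j+1}(z)$, so the third sum has expectation at most
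$$\sum_z\sum_j(f_j(z)-f_{j+1}(z))\log\frac1{f_j(z)}\le n\int_0^1\log\frac1t\,dt=n.$$
Thus $\mathbb E\Theta\le(2+L+2\varepsilon)n$ by Lemma 2.4.

By Markov's inequality, $\Theta\le(1+\varepsilon)(2+L+2\varepsilon)n$ with probability at least $\varepsilon/2$, while $k>n/\sqrt M$ with probability at most $3/\sqrt M$. Also, $\sum_{v\in X}x_v\ge(1-\varepsilon)n$ with probability $1-o(1)$. Together with Lemmas 2.3 and 2.5, this shows that with probability at least $\varepsilon/4$ every round is regular, $k\le n/\sqrt M$, $\phi$ is flexible, and
$$\Xi\ge-(1+L+\sqrt\varepsilon)n.$$

Let $P_r$ be the number of flexible partial embeddings which omit exactly $r$ vertices. By Claim 2.6 and Stirling's formula, some $r\le n/\sqrt M$ satisfies
$$P_r\,n^r\ge\frac{\varepsilon}{4n}(1-\varepsilon)^n\,n^n\,e^{-(1+L+\sqrt\varepsilon)n}\ge n!\,e^{-(L+2\sqrt\varepsilon)n}.\tag{2.8}$$

Take one of these $P_r$ partial embeddings, $\phi_0$, and list its omitted vertices as $u_1,\dots,u_r$ according to a fixed order on $X$. Choose an ordering $h_1,\dots,h_r$ of its unused locations. For $i=1,\dots,r$ in turn, absorb $u_i$ and $h_i$ using a switch $v_i$ which is still at $\phi_0(v_i)$. By flexibility there are at least $r!\,(\alpha n)^r$ ways to do this, and each produces an embedding $\psi$ of $F$.

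Conversely, $\psi$, the set $\{u_1,\dots,u_r\}$ and the sequence $(v_1,\dots,v_r)$ determine all of these choices. Indeed, $h_i=\psi(v_i)$ and $\phi_0(v_i)=\psi(u_i)$, and $\phi_0$ agrees with $\psi$ on the rest of its domain. Hence
$$\operatorname{emb}(F,G)\ge\frac{P_r\,r!\,(\alpha n)^r}{\binom nr n^r}\ge P_r\,n^r\Big(\frac{\alpha r^2}{e^2n^2}\Big)^r\ge P_r\,n^r\,e^{-\varepsilon n},$$
where the last step uses $r/n\le M^{-1/2}\ll\alpha,\varepsilon$. With (2.7) and (2.8), and as $\varepsilon\ll\gamma$, this gives the bound in Theorem 1.2. This contradicts the choice of $F$ and $G$, so it remains to prove the claim.

*Proof of Claim 2.6.* Condition on the set of wild vertices and on all clocks outside $U_0$. When $\phi=\phi_0$, the score is a function of $x=(x_v)_{v\in U_0}$. Let $\Omega$ be the set of $x$ for which this function is at least $\lambda$ and every $v\in U_0$ is lucky and satisfies $y_v<w(\phi_0(v))$. The event in the claim can occur only if $x\in\Omega$.

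Given $x\in\Omega$, applying (2.3) and (2.4) round by round bounds the probability of the event by
$$\prod_{v\in U_0}\frac1{(1-\varepsilon)n\,f_{j(v)}(\phi_0(v))\,\sigma_v\,(b-qd^-(v))}.$$
Multiply by the density $\prod_{v\in U_0}e^{-x_v}$ and integrate. By the definition of the score, the probability of the event is at most
$$e^{-\lambda}((1-\varepsilon)n)^{-|U_0|}\int_\Omega\ \prod_{v\in U_0}\frac{e^{y_v-w(\phi_0(v))}}{\sigma_v}\,dx.$$
By Lemma 2.2(ii), we may change variables from clocks to thresholds, and the factors $1/\sigma_v$ form exactly the Jacobian. So the integral is at most
$$\prod_{v\in U_0}\int_{-\infty}^{w(\phi_0(v))}e^{y-w(\phi_0(v))}\,dy=1.$$
This proves the claim, and hence the theorem. ∎

### 2.5 Counting packings

We begin with the extremal example.

**Proposition 2.7.** *Let $s=o(n)$, and let $G$ be the complete $s$-partite graph on $n$ vertices with parts as equal as possible. If $F$ is an $n$-vertex disjoint union of cliques, each with at most $s$ vertices, then*
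$$\operatorname{emb}(F,G)\le e^{o(n)}\,n!\prod_{v\in V(F)}\pi_{d(v)}(1/s).$$

*Proof.* Let $n_1,\dots,n_s$ be the part sizes. The graph $F$ has exactly $s^n\prod_v\pi_{d(v)}(1/s)$ proper $s$-colourings, and each arises from at most $\prod_in_i!$ embeddings. The number $n!/\prod_in_i!$ is the largest of $\binom{n+s-1}{s-1}=e^{o(n)}$ multinomial coefficients with sum $s^n$. Hence $s^n\prod_in_i!\le e^{o(n)}n!$. ∎

*Proof of Theorem 1.3.* Let $0<\gamma\le1-c$, and let $F_1$ and $F_2$ have maximum degrees $\Delta_1\le\Delta_2$ with $(\Delta_1+1)(\Delta_2+1)\le cn$. Then $\Delta_1\le\sqrt n$, and we may assume that $\Delta_1\ge1$.

Put $q=c/(\Delta_1+1)$. The complement $\overline{F_2}$ has minimum degree at least $(1-q)n$. Moreover, $\log\pi_{\Delta_1}(q)$ is a left Riemann sum of the decreasing function $\log(1-ct)$ on $[0,1]$, so it is at least $-\kappa(c)$. As $\pi_d(q)$ is decreasing in $d$, Theorem 1.2 gives
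$$\operatorname{emb}(F_2,\overline{F_1})=\operatorname{emb}(F_1,\overline{F_2})\ge e^{-(\kappa(c)+\gamma)n}\,n!\tag{2.9}$$
whenever $n$ is large in terms of $\gamma$ alone. This proves the lower bound.

For the upper bound, fix $r$ and put $s=\lceil r/c\rceil+1$. Let $F_1$ consist of $\lfloor n/r\rfloor$ disjoint copies of $K_r$ and fewer than $r$ isolated vertices. Let $F_2$ consist of $s$ disjoint cliques with sizes as equal as possible. For large $n$ we have $(\Delta_1+1)(\Delta_2+1)=r\lceil n/s\rceil\le cn$. By Proposition 2.7, a random bijection packs these graphs with probability at most $e^{o(n)}\pi_{r-1}(1/s)^n$. Finally, $\log\pi_{r-1}(1/s)\to-\kappa(c)$ as $r\to\infty$. ∎

*Proof of Theorem 1.1.* If $\Delta\le\sqrt n$, the result follows from Theorem 1.2, since $\pi_d(q)$ is decreasing in $d$. Otherwise, put $c=q(\Delta+1)\le1-\gamma$, so that $(\Delta(F)+1)(\Delta(\overline G)+1)\le cn$. By (2.9) with $\gamma/2$ in place of $\gamma$, we have $\operatorname{emb}(F,G)\ge e^{-(\kappa(c)+\gamma/2)n}n!$. Comparing left and right Riemann sums gives
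$$\log\pi_\Delta(q)\le-\kappa(c)+\frac{\log(1/\gamma)}{\Delta+1}\le-\kappa(c)+\frac\gamma2,$$
and the result follows. ∎

## A Proof of Lemma 2.3

We use McDiarmid's inequality [20] in the following form. If $g$ is a function of $n$ independent random variables, and changing one of them changes $g$ by at most $\Lambda$, then
$$\mathbb P(|g-\mathbb Eg|\ge t)\le2\exp\big(-2t^2/(n\Lambda^2)\big).$$

For $v\in X$, let $\omega_v$ consist of $x_v$, the clocks of any dummy points of $v$, whether $v$ is wild, its tickets, and $\xi_v$. The variables $\omega_v$ are independent, and $\omega=(\omega_v)_{v\in X}$ determines the process.

Let $J(\omega)$ be the graph on $X$ in which $u$ and $v$ are adjacent if some ticket of $u$ and some ticket of $v$ give clashing placements. Call $\omega$ *tame* if $J(\omega)$ has maximum degree at most $\log n$. Given $\omega_v$, the degree of $v$ is a sum of independent indicators with total mean at most $T^2(1+q\Delta)\le2T^2$. Hence $\omega$ fails to be tame with probability at most
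$$n\,(2T^2)^{\lceil\log n\rceil}/\lceil\log n\rceil!=o(1).$$

Let $\omega$ and $\omega'$ be tame, and let $\operatorname{dist}(\omega,\omega')$ be the number of coordinates in which they differ. Let $A$ be the set of vertices whose coordinate or threshold differs between them. Then $|A|\le(\Delta+1)\operatorname{dist}(\omega,\omega')$ in Case A, and $|A|=\operatorname{dist}(\omega,\omega')$ in Case B.

The bid of a vertex is determined by its own coordinate, its threshold, and the earlier placements of its neighbours in $J$. Whether the bid is accepted depends in addition only on the bids of those neighbours. By induction, after $j$ rounds the two runs agree on every vertex at distance more than $2j$ from $A$ in $J(\omega)\cup J(\omega')$. So they differ on at most $|A|(2\log n+1)^{2K}$ vertices. Since $f_j\ge\eta$, for large $n$ the two values of any $\mu_j(S)$ differ by at most $\Lambda\operatorname{dist}(\omega,\omega')$, where $\Lambda=(\log n)^{2K+1}$.

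Fix $j$ and $S$, and define
$$g(\omega)=\min\Big\{n/\eta,\ \inf_{\omega'\text{ tame}}\big(\mu_j(S)(\omega')+\Lambda\operatorname{dist}(\omega,\omega')\big)\Big\}.$$
Changing one coordinate changes $g$ by at most $\Lambda$, and $g=\mu_j(S)$ whenever $\omega$ is tame. Both functions take values in $[0,n/\eta]$, so $\mathbb Eg=|S|+o(n)$. By McDiarmid's inequality,
$$\mathbb P\big(\omega\text{ is tame and }|\mu_j(S)-|S||>\eta^2n\big)\le2\exp\big(-\eta^4n/(2\Lambda^2)\big).$$
The definition of a regular round involves at most $K(n+1)^{2\Delta+1}=\exp(O(\sqrt n\log n))$ pairs $(j,S)$ in total. None of these bounds depends on $w$, so a union bound completes the proof. ∎
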